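\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\clos}{\operatorname{clos}}
\newcommand{\cone}{\operatorname{cone}}

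\title[Entropy and dimension of stretched laminations]{On the entropy and the dimension of maximally stretched laminations in hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a hyperbolic manifold $\Gamma\backslash\HH^n$ and an isometric action $\rho$ of $\Gamma$ on a space $N$, we study the best Lipschitz problem
\[
\min\Big\{\Lip(f):\ f:\HH^n\to N,\ f(\gamma x)=\rho(\gamma)f(x)\Big\}.
\]
In the settings of Thurston, Gu\'eritaud--Kassel and Daskalopoulos--Uhlenbeck, the minimizers stretch maximally the leaves of a compact geodesic lamination. For $n=2$ this lamination has zero entropy and Hausdorff dimension one, by the theorem of Birman and Series. Their proof depends on the order of disjoint curves in the plane, which is lost for $n\geq3$.

We prove that both conclusions hold in every dimension, for every $\mathrm{CAT}(-1)$ target and every Lipschitz constant larger than one. This is a consequence of a purely geometric criterion: a compact lamination has zero entropy and dimension one if the angle between nearby leaves is asymptotically at most their distance. The criterion fails if the distance is multiplied by any factor larger than one.

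The proof has four ingredients:
\begin{enumerate}
\item a cross ratio inequality for pairs of stretched leaves;
\item the symmetry of the cones of directions of the conditional measures on asymptotic leaves;
\item a formula recovering the past of a leaf from two of its futures by orthogonal projection;
\item a bound on the information that two futures carry about their common past.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S_intro}

Let $M=\Gamma\backslash\HH^n$, $n\geq2$, be a complete hyperbolic manifold, and let $\rho$ be an isometric action of $\Gamma$ on a metric space $N$. The \emph{best Lipschitz problem} is
\begin{equation}\label{E_best}
\min\Big\{\Lip(f):\ f:\HH^n\to N,\ f(\gamma x)=\rho(\gamma)f(x)\ \ \forall\,\gamma\in\Gamma\Big\}.
\end{equation}
A $C$-Lipschitz map $f$ \emph{stretches maximally} a complete geodesic $\ell$ if
\begin{equation}\label{E_stretch}
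d_N\big(f(x),f(y)\big)=C\,d(x,y)\qquad\forall\,x,y\in\ell .
\end{equation}
A \emph{geodesic lamination} of $M$ is a nonempty, closed, $\Gamma$-invariant family $\LL$ of pairwise disjoint complete geodesics of $\HH^n$, called \emph{leaves}. We write $|\LL|\subset M$ for the projection of their union, and we call $\LL$ \emph{compact} if $|\LL|$ is compact. In that case its \emph{entropy} $h(\LL)$ is the topological entropy of the geodesic flow on the unit vectors of $M$ tangent to the leaves.

Thurston \cite{Thu} studied \eqref{E_best} for maps between hyperbolic surfaces, and found that the obstruction to lowering the Lipschitz constant is a maximally stretched geodesic lamination. Gu\'eritaud and Kassel \cite{GK} extended this to every dimension: if $\Gamma$ is geometrically finite, $N=\HH^n$, and the minimum is attained and larger than one, then all minimizers stretch maximally a common compact lamination. For closed $M$ and $N=\R$, such laminations were constructed by Daskalopoulos and Uhlenbeck \cite{DU} from $\infty$-harmonic maps, and by Farre, Landesberg and Minsky \cite{FLM} in their study of horospherical orbit closures. The scalar problem is closely related to Mather's minimizing measures \cite{Mat}, a point of view taken by Dai and Knieper \cite{DK} in variable negative curvature.

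These results give the existence of the lamination. The problem we address is its size. We first recall what happens on surfaces.

If $n=2$, disjoint geodesic arcs crossing a fundamental polygon are ordered. A long simple geodesic segment is then determined combinatorially by its two ends and by the number of times it joins each pair of sides. This leaves only polynomially many possibilities for a segment of length $T$. From this count Birman and Series \cite{BS} deduced that the union of all simple complete geodesics of a closed hyperbolic surface has Hausdorff dimension one. The same count gives $h(\LL)=0$. The stretching condition \eqref{E_stretch} is used only to know that the leaves are disjoint.

Other results of this kind are also two-dimensional. Bochi and Rams \cite{BR}, following ideas of Bousch and Mairesse \cite{BM}, proved that the Lyapunov-optimizing measures of dominated non-overlapping $2\times2$ one-step cocycles have zero entropy. They use optimality to constrain the positions of four points of the projective line. Recently Canary and Kim \cite{CK} proved the vanishing of the extremal entropy for two distinct points of Teichm\"uller space.

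For $n\geq3$ disjoint geodesics can wind around each other, and there is no order to exploit. Zeghib \cite{Zeg} proved that a closed hyperbolic $3$-manifold has no continuous geodesic foliation, so that a lamination cannot fill it. Rudd \cite{Rud} found families of Dehn fillings in which the stretched lamination consists of closed geodesics. To our knowledge, it has remained open whether maximally stretched laminations in dimension $n\geq3$ always have zero entropy and dimension one. We prove that they do.

\subsection{The Birman--Series theorem in general dimension}\label{Ss_main}

The first task is to find a property which replaces planarity. Two oriented leaves without common endpoints have a common perpendicular. Let $\delta>0$ be its length, and let $\theta\in[0,\pi]$ be the angle between the two leaves after parallel transport along it.

\begin{definition}\label{D_twist}
The \emph{twist} of a geodesic lamination $\LL$ is
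\[
\tau(\LL):=\lim_{\eps\searrow0}\ \sup\Big\{\frac{\theta}{\delta}:\ \delta+\theta\leq\eps\Big\}\in[0,+\infty].
\]
The supremum is taken over the pairs of oriented leaves without common endpoints, and $\sup\emptyset=0$.
\end{definition}

On a surface $\theta\in\{0,\pi\}$, so every lamination has twist zero. The next theorem therefore contains the dimension statement of Birman and Series recalled above.

\begin{theorem}\label{T_twist}
Let $M$ be a complete hyperbolic manifold of dimension $n\geq2$.
\begin{enumerate}
\item Every compact geodesic lamination $\LL$ of $M$ with $\tau(\LL)\leq1$ satisfies $h(\LL)=0$.
\item The union of the sets $|\LL|$ over all such laminations has packing dimension at most one. In particular each $|\LL|$ has Hausdorff dimension one.
\end{enumerate}
\end{theorem}

Here is the idea of the proof. Let $\mu$ be an ergodic measure carried by $\LL$, and let $(\eta,\xi)$ be a typical leaf, oriented from $\eta$ to $\xi$. Place $\xi$ at infinity, so that the rest of $\partial\HH^n$ is a Euclidean space. Conditioning $\mu$ on the future of the leaf gives a measure on the possible backward endpoints. Call $Y$ its support.

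Suppose that $(\eta,\xi')$ is another leaf. The condition $\tau(\LL)\leq1$ says that $\eta$ is, to first order, the point of $Y$ nearest to $\xi'$. Thus the directions of $Y$ at $\eta$ lie in a half-space. By stationarity the cone of these directions is the same at all scales and at almost all points of $Y$, and this forces it to be symmetric. Hence $\xi'-\eta$ is orthogonal to $Y$, that is,
\begin{equation}\label{E_idea}
\eta\ \text{is the orthogonal projection of $\xi'$ on the affine hull of $Y$.}
\end{equation}

Projections are $1$-Lipschitz. So the future of the leaf, together with $3m$ steps of a second future, determines the position of the leaf $m$ steps in the past, up to a bounded error. On the other hand, if the two futures are chosen independently given the past, then they carry only $o(m)$ information about those $m$ steps. The entropy must therefore vanish.

The fact that the cone of directions depends only on the future is an elementary instance of the invariance principle of Ledrappier \cite{Led}. The asymptotic independence of past and future is classical, and also underlies the asymptotic product structure of hyperbolic measures \cite{BPS}. We prove the statements that we need directly.

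For twist larger than one, the half-space is replaced by the complement of a narrower cone, and symmetry no longer gives orthogonality. The theorem itself fails at the same point.

\begin{theorem}\label{T_sharp}
For every $n\geq3$ and $\eps>0$ there are a convex cocompact hyperbolic $n$-manifold and a compact geodesic lamination $\LL$ of it such that
\[
\tau(\LL)\leq1+\eps,\qquad h(\LL)>0,\qquad \dim_{\mathcal H}|\LL|>1 .
\]
\end{theorem}

Maximal stretching gives the critical bound $\tau\leq1$. No equivariance of the map is needed for this.

\begin{theorem}\label{T_stretch}
Let $\LL$ be a compact geodesic lamination of a complete hyperbolic $n$-manifold. Assume that its leaves are maximally stretched by a $C$-Lipschitz map $f:\HH^n\to N$, where $N$ is a $\mathrm{CAT}(-1)$ space and $C>1$. Then $\tau(\LL)\leq1$. Consequently $h(\LL)=0$ and $\dim_{\mathcal H}|\LL|=1$.

If $N$ is an $\R$-tree, in particular if $N=\R$, the same holds for every $C>0$.
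\end{theorem}

\begin{remark}\label{R_sharp}
The assumption $C>1$ cannot be weakened to $C\geq1$. Indeed, the identity of $\HH^n$ stretches maximally the laminations of Theorem \ref{T_sharp}. Our proof gives no rate: we obtain a subexponential count of leaf segments, whereas on surfaces the count is polynomial.
\end{remark}

We now return to \eqref{E_best}. Let $j,\rho$ be two representations of a group $\Gamma_0$ in $\mathrm{Isom}(\HH^n)$, with $j$ injective, discrete and geometrically finite. Let $C(j,\rho)$ be the infimum of the Lipschitz constants of the $(j,\rho)$-equivariant maps of $\HH^n$. If it is finite and attained, the \emph{stretch locus} $E(j,\rho)\subset\HH^n$ of \cite{GK} is the set of points at which every minimizer has local Lipschitz constant $C(j,\rho)$. The representation $\rho$ need not be discrete or injective.

\begin{theorem}\label{T_final}
Let $n\geq2$.
\begin{enumerate}
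\item If $1<C(j,\rho)<+\infty$ and the infimum is attained, then the Thurston--Gu\'eritaud--Kassel lamination $E(j,\rho)$ has zero entropy and Hausdorff dimension one.
\item Let $M$ be a closed hyperbolic $n$-manifold and let $u:M\to\R/\Z$ have Lipschitz constant $L>0$. The complete geodesics along which $u$ has constant slope $L$, if there are any, form a lamination of zero entropy and Hausdorff dimension one.
\end{enumerate}
\end{theorem}

If $\Gamma_0$ has torsion, the entropy in Point (1) is computed in a finite manifold cover. Point (2) covers the laminations of \cite{DU,FLM,Rud}.

\subsection{Structure of the paper}

Section \ref{S_notation} fixes the notation and states the standard facts on hyperbolic geometry and entropy that we use.

In Section \ref{S_twist} we express the twist by cross ratios. We show that stretched leaves have twist at most one (Proposition \ref{P_ptolemy}), and we turn this bound into a nearest point property (Proposition \ref{P_nearest}).

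In Section \ref{S_disint} we disintegrate an invariant measure with respect to the future. The main step is the symmetry of the cones of directions (Proposition \ref{P_cone}), which gives the projection formula \eqref{E_idea}.

Theorem \ref{T_twist} is proved in Section \ref{S_proof}, and the examples of Theorem \ref{T_sharp} are built in Section \ref{S_example}. Section \ref{S_final} deduces the remaining theorems. Appendix \ref{A_notation} lists the main symbols.

\section{General notation and definitions}\label{S_notation}

The group $\Gamma$ is discrete and torsion-free. The letter $c$ denotes a positive constant, which may change from line to line but never depends on the time parameters $t$, $T$, $m$, $k$. For $Y\subset\R^n$ and $z\in\R^n$ we set
\[
\cone(Y,z):=\clos\big\{r(y-z):\ r\geq0,\ y\in Y\big\}.
\]
This closed cone need not be convex. We write $\aff Y$ for the affine hull of $Y$, and $\mathtt p_A$ for the orthogonal projection on an affine subspace $A$.

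\subsection{Hyperbolic space and cross ratios}

We use the ball model, with origin $o$ and boundary $\Sph^{n-1}\subset\R^n$. The hyperbolic distance is $d$, the closed hyperbolic balls are $B(x,R)$, and $|\cdot|$ is the Euclidean norm. Geodesics have unit speed, and $(\eta,\xi)$ is the geodesic oriented from $\eta$ to $\xi$. By discreteness, the number of $\gamma\in\Gamma$ with $\gamma o\in B(x,R)$ is bounded independently of $x$.

\begin{lemma}\label{L_geo}
For all $R,L>0$ there is $c$ with the following property. If $\ell=(\eta,\xi)$ and $\ell'=(\eta',\xi')$ satisfy $\ell(0),\ell'(0)\in B(o,R)$, and $t\geq0$, then
\begin{enumerate}
\item $|\xi-\eta|\geq1/c$;
\item if $d(\ell(t),\ell'(t))\leq2R$, then $|\xi-\xi'|\leq ce^{-t}$;
\item if $|\xi-\xi'|\leq Le^{-t}$, then $d(\ell(t),\ell'(t))\leq c$;
\item if $d(\ell(t),\ell'(t))\leq2R$ and $d(\ell(-t),\ell'(-t))\leq2R$, then $d(\ell'(0),\ell)\leq ce^{-t}$.
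\end{enumerate}
Points (2) and (3) also hold with $\eta,\eta',\ell(-t),\ell'(-t)$ in place of $\xi,\xi',\ell(t),\ell'(t)$.
\end{lemma}

\begin{proof}
The geodesics meeting $B(o,R)$ form a compact family, which gives (1). Let $r_\xi$ be the ray from $o$ to $\xi$. The function $d(\ell(t),r_\xi(t))$ is convex and bounded for $t\geq0$, hence at most $R$. Points (2) and (3) then follow from
\[
\sinh\frac{d(r_\xi(t),r_{\xi'}(t))}{2}=\frac{|\xi-\xi'|}{2}\,\sinh t .
\]
Point (4) follows from (2), applied at both ends, because a geodesic depends smoothly on its endpoints.
\end{proof}

For $\xi\in\Sph^{n-1}$, the inversion $\iota_\xi(z):=(z-\xi)/|z-\xi|^2$ sends $\xi$ to infinity and satisfies
\begin{equation}\label{E_inv}
|\iota_\xi(z)-\iota_\xi(z')|=\frac{|z-z'|}{|z-\xi|\,|z'-\xi|}.
\end{equation}
An isometry $g$ of $\HH^n$ extends to a M\"obius map of $\R^n\cup\{\infty\}$. The M\"obius map $\iota_{g\xi}\circ g\circ\iota_\xi^{-1}$ fixes $\infty$, so it is a Euclidean similarity.

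To two geodesics $(\eta,\xi)$, $(\eta',\xi')$ with four distinct endpoints we associate the M\"obius invariant cross ratios
\begin{equation}\label{E_ab}
a:=\frac{|\xi-\eta'|\,|\xi'-\eta|}{|\xi-\eta|\,|\xi'-\eta'|},\qquad
b:=\frac{|\xi-\xi'|\,|\eta-\eta'|}{|\xi-\eta|\,|\xi'-\eta'|}.
\end{equation}
The two geodesics lie in a copy of $\HH^3$. In its upper half-space model we can normalize them to $(-1,1)$ and $(-e^{\zeta},e^{\zeta})$, where $\zeta=\delta+i\theta$, and $\delta=0$ exactly when they intersect. Then $a=|\cosh(\zeta/2)|^2$ and $b=|\sinh(\zeta/2)|^2$, that is,
\begin{equation}\label{E_abdt}
a-1=\sinh^2\frac\delta2-\sin^2\frac\theta2,\qquad b=\sinh^2\frac\delta2+\sin^2\frac\theta2 .
\end{equation}
In particular $a+b=\cosh\delta$, and the geodesics intersect if and only if $a+b=1$.

\subsection{Entropy of the geodesic flow}\label{Ss_entropy}

Let $\phi$ be the time one map of the geodesic flow, on $T^1M$ or on $T^1\HH^n$. For a compact lamination $\LL$, let $K\subset T^1M$ be the compact invariant set of the unit vectors tangent to the leaves. For $v,v'\in K$ and $m\geq1$, let $d_m(v,v')$ be the maximal distance in $M$ between the corresponding geodesics at equal times in $[0,m]$. These are the Bowen metrics of $\phi$ associated with $d_1$.

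Let $N(m,\eps)$ be the least number of $d_m$-balls of radius $\eps$ which cover $K$. For a probability measure $\mu$ on $K$, let $N_\mu(m,\eps)$ be the least number of them which cover a set of measure at least $1/2$. By the definition of topological entropy and the variational principle \cite{Wal},
\begin{equation}\label{E_var}
h(\LL)=\sup_{\eps>0}\ \limsup_{m\to\infty}\frac{\log N(m,\eps)}{m}=\sup\big\{h_\mu(\phi):\ \mu\text{ ergodic for }\phi\text{ on }K\big\}.
\end{equation}
For ergodic $\mu$, Katok's formula \cite[Theorem 1.1]{Kat} states that
\begin{equation}\label{E_katok}
h_\mu(\phi)=\sup_{\eps>0}\ \limsup_{m\to\infty}\frac{\log N_\mu(m,\eps)}{m}.
\end{equation}

\subsection{Conditional measures and information}\label{Ss_cond}

Let $Z$ be a random point of $\R^n$, let $\FF$ be a $\sigma$-algebra, and let $Y$ be the support of the conditional law of $Z$ given $\FF$. Then $Y$ is an $\FF$-measurable random closed set which contains $Z$ almost surely. It is almost surely contained in any other random closed set with these two properties.

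We write $H(\cdot)$ and $H(\cdot\,|\,\cdot)$ for Shannon entropy and conditional entropy. Let $(\gamma_t)_{t\in\Z}$ be a stationary process with finitely many values, and let $\bar h$ be its entropy rate. By the chain rule and stationarity,
\[
H\big(\gamma_1,\dots,\gamma_m\,\big|\,(\gamma_t)_{t\leq0}\big)=m\bar h=H\big(\gamma_{1-m},\dots,\gamma_0\,\big|\,(\gamma_t)_{t\geq1}\big).
\]
Thus a block of length $m$ loses the same amount of entropy whether we condition on all that precedes it or on all that follows it. This amount is
\begin{equation}\label{E_excess}
e_m:=H(\gamma_1,\dots,\gamma_m)-m\bar h=o(m).
\end{equation}

\section{The twist of maximally stretched laminations}\label{S_twist}

\subsection{Cross ratios of stretched leaves}

In the next lemma, $a$ and $b$ range over the cross ratios of the pairs of oriented leaves without common endpoints.

\begin{lemma}\label{L_twist}
Let $\LL$ be a geodesic lamination and $\kappa\in(0,1)$.
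\begin{enumerate}
\item If $\tau(\LL)\leq1$, then $1-a\leq\kappa b$ whenever $b$ is small enough.
\item If $1-a\leq\kappa b$ whenever $b$ is small enough, then $\tau(\LL)^2\leq(1+\kappa)/(1-\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E_abdt}, $b\to0$ if and only if $\delta+\theta\to0$, and
\[
\frac{1-a}{b}=\frac{q^2-1}{q^2+1},\qquad q:=\frac{\sin(\theta/2)}{\sinh(\delta/2)} .
\]
Both statements follow, since $q=(1+o(1))\,\theta/\delta$ as $\delta+\theta\to0$.
\end{proof}

We use one property of the target. By a theorem of Nica and \v Spakula \cite{NS}, every $\mathrm{CAT}(-1)$ space is strongly hyperbolic. This means that any four points, with mutual distances $d_{ij}$, satisfy
\begin{equation}\label{E_NS}
e^{(d_{12}+d_{34})/2}\leq e^{(d_{14}+d_{23})/2}+e^{(d_{13}+d_{24})/2}.
\end{equation}

\begin{proposition}\label{P_ptolemy}
Let $N$ be $\mathrm{CAT}(-1)$ and let $f:\HH^n\to N$ be $C$-Lipschitz, with $C>1$. Any two maximally stretched geodesics with four distinct endpoints satisfy
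\begin{equation}\label{E_ptolemy}
a^C+b^C\geq1 .
\end{equation}
Consequently distinct maximally stretched geodesics are disjoint, and a lamination made of such geodesics has twist at most one.
\end{proposition}

\begin{proof}
Call the geodesics $\ell$, $\ell'$, and set $x=\ell(t)$, $y=\ell(-t)$, $x'=\ell'(t)$, $y'=\ell'(-t)$. Apply \eqref{E_NS} to $f(x),f(y),f(x'),f(y')$. Using \eqref{E_stretch} on the left and the Lipschitz bound on the right, we get
\[
e^{C(d(x,y)+d(x',y'))/2}\leq e^{C(d(x,y')+d(x',y))/2}+e^{C(d(x,x')+d(y,y'))/2}.
\]
Divide by the left-hand side and let $t\to+\infty$. All six distances tend to infinity, and in the ball model
\[
\sinh\frac{d(p,p')}{2}=\frac{|p-p'|}{\sqrt{(1-|p|^2)(1-|p'|^2)}} .
\]
The denominators cancel in each quotient, and the limit is \eqref{E_ptolemy}.

Two distinct intersecting geodesics have four distinct endpoints and $a+b=1$, with $a,b>0$. Since $C>1$, this contradicts \eqref{E_ptolemy}. Finally, for $b<1$ inequality \eqref{E_ptolemy} gives
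\[
a\geq(1-b^C)^{1/C}\geq1-b^C .
\]
So Point (2) of Lemma \ref{L_twist} applies with every $\kappa\in(0,1)$.
\end{proof}

\subsection{From the twist to nearest points}

For $\xi\in\Sph^{n-1}$ define
\[
P_\xi:=\big\{\iota_\xi(\eta'):\ (\eta',\xi)\in\LL\big\}\subset\R^n .
\]
This is the set of the backward endpoints of the leaves ending at $\xi$, seen with $\xi$ at infinity.

\begin{proposition}\label{P_nearest}
Assume $\tau(\LL)\leq1$. Let $(\eta,\xi)$ and $(\eta,\xi')$ be leaves with $\xi'\neq\xi$, and set $Z:=\iota_\xi(\eta)$, $X:=\iota_\xi(\xi')$. For every $\eps>0$ there is $r>0$ such that
\[
(z-Z)\cdot(X-Z)\leq\eps\,|z-Z|\qquad\text{for all }z\in P_\xi\text{ with }|z-Z|\leq r .
\]
\end{proposition}

\begin{proof}
Note that $X\neq Z$, because $\xi'\neq\eta$. Let $z=\iota_\xi(\eta')\in P_\xi$ with $0<|z-Z|<|X-Z|$. The leaves $(\eta',\xi)$ and $(\eta,\xi')$ then have four distinct endpoints. By \eqref{E_ab} and \eqref{E_inv}, their cross ratios are
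\[
a=\frac{|\xi-\eta|\,|\xi'-\eta'|}{|\xi-\eta'|\,|\xi'-\eta|}=\frac{|X-z|}{|X-Z|},\qquad
b=\frac{|\xi-\xi'|\,|\eta'-\eta|}{|\xi-\eta'|\,|\xi'-\eta|}=\frac{|z-Z|}{|X-Z|}.
\]
Fix $\kappa\in(0,1)$. By Point (1) of Lemma \ref{L_twist}, if $|z-Z|$ is small then $a\geq1-\kappa b>0$, and hence $a^2\geq1-2\kappa b$. On the other hand
\[
a^2=1-2\,\frac{(z-Z)\cdot(X-Z)}{|X-Z|^2}+b^2 .
\]
Therefore $(z-Z)\cdot(X-Z)\leq(\kappa+b/2)\,|X-Z|\,|z-Z|$. It remains to choose $\kappa$, and then $r$, small enough.
\end{proof}

\section{Disintegration of invariant measures along asymptotic leaves}\label{S_disint}

Throughout this section $\LL$ is a compact lamination and $\mu$ is a $\phi$-invariant ergodic probability measure on $K$. The bound on the twist is used only in Section \ref{Ss_proj}.

\subsection{Past and future}\label{Ss_coding}

Choose $R$ and a Borel map $v\mapsto\tilde v$ which lifts each $v\in K$ to a vector of $T^1\HH^n$ based in $B(o,R)$. Let $\ell_v=(\eta(v),\xi(v))$ be the leaf with initial vector $\tilde v$. For $t\in\Z$, define $g_t(v)\in\Gamma$ by
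\[
\phi^t(\tilde v)=g_t(v)\,\widetilde{\phi^tv}.
\]
Then $g_{s+t}(v)=g_s(v)\,g_t(\phi^sv)$, and
\begin{equation}\label{E_cocycle}
\ell_v(t)\in B\big(g_t(v)o,R\big),\qquad \xi(v)=g_t(v)\,\xi(\phi^tv),\qquad \eta(v)=g_t(v)\,\eta(\phi^tv).
\end{equation}
The increments $\gamma_t:=g_{t-1}^{-1}g_t=g_1\circ\phi^{t-1}$ form a stationary process on $(K,\mu)$. They take values in the finite set
\[
\mathcal A:=\{\gamma\in\Gamma:\ d(o,\gamma o)\leq2R+1\}.
\]
For $t\geq0$ consider the $\sigma$-algebras
\[
\FF_t:=\sigma(\gamma_s:\ s>-t),\qquad \PP_t:=\sigma(\gamma_s:\ s\leq t).
\]
We call $\FF_0$ the \emph{future} and $\PP_0$ the \emph{past}. Both families increase to the $\sigma$-algebra generated by the whole process. We have
\[
g_t=\gamma_1\cdots\gamma_t,\qquad g_{-t}=\gamma_0^{-1}\cdots\gamma_{1-t}^{-1}.
\]
By \eqref{E_cocycle}, $\xi=\lim g_to$ is a function of the future, and $\eta=\lim g_{-t}o$ is a function of the past.

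\begin{lemma}\label{L_dicho}
Either $\xi$ is almost surely equal to a function of the past, or the conditional law of $\xi$ given $\PP_0$ is almost surely without atoms.
\end{lemma}

\begin{proof}
Let $p(v)$ be the mass of $\{\xi(v)\}$ for the conditional law of $\xi$ given $\PP_0$. Since $g_t$ is $\PP_t$-measurable, \eqref{E_cocycle} and the invariance of $\mu$ show that $p(\phi^tv)$ is the mass of $\{\xi(v)\}$ for the conditional law of $\xi$ given $\PP_t$.

Enumerate the atoms of the conditional law given $\PP_0$ by $\PP_0$-measurable functions $\zeta_1,\zeta_2,\dots$. By martingale convergence, almost surely on $\{\xi=\zeta_i\}$ we have
\[
p\circ\phi^t=\mu(\xi=\zeta_i\,|\,\PP_t)\longrightarrow1 .
\]
Thus $p\circ\phi^t\to1$ almost surely on $\{p>0\}$. If this set has positive measure, the ergodic theorem gives $\int p\,d\mu=1$, which is the first alternative. Otherwise $p=0$ almost surely, which is the second.
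\end{proof}

\subsection{Cones of directions of the conditional measures}

Set $Z(v):=\iota_{\xi(v)}(\eta(v))$. For $t\geq0$, let $\nu_t(v)$ be the conditional law of $Z$ given $\FF_t$, chosen as a function of $(\gamma_s(v))_{s>-t}$. Let $Y_t(v)$ be its support, and define the \emph{cone of directions}
\[
D_t:=\cone(Y_t,Z).
\]

\begin{lemma}\label{L_supports}
Almost surely, for all $t\geq0$:
\begin{enumerate}
\item $Z\in Y_{t+1}\subset Y_t\subset P_\xi$ and $\diam Y_t\leq ce^{-t}$;
\item $D_t(v)=O_t(v)\,D_0(\phi^{-t}v)$, where $O_t$ is an $\FF_t$-measurable orthogonal matrix.
\end{enumerate}
\end{lemma}

\begin{proof}
The relations $Z\in Y_{t+1}\subset Y_t$ follow from Section \ref{Ss_cond}. Let $Q_t$ be the set of the points $\iota_\xi(\eta')$ for which some parametrized leaf $\ell'=(\eta',\xi)$ satisfies
\[
\ell'(0)\in B(o,R),\qquad \ell'(-t)\in B(g_{-t}o,R).
\]
It is an $\FF_t$-measurable compact subset of $P_\xi$, and it contains $Z$. Hence it contains $Y_t$. Its diameter is at most $ce^{-t}$, by \eqref{E_inv} and Points (1), (2) of Lemma \ref{L_geo}. This proves (1).

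The similarity
\[
S_t(v):=\iota_{\xi(v)}\circ g_{-t}(v)\circ\iota^{-1}_{\xi(\phi^{-t}v)}
\]
is $\FF_t$-measurable, and $Z(v)=S_t(v)\big(Z(\phi^{-t}v)\big)$ by \eqref{E_cocycle}. Moreover $\FF_t$ is the pull-back of $\FF_0$ by the measure preserving map $\phi^{-t}$. Therefore $\nu_t(v)$ is the image of $\nu_0(\phi^{-t}v)$ under $S_t(v)$, and $Y_t(v)=S_t(v)\,Y_0(\phi^{-t}v)$. Point (2) follows, with $O_t$ the orthogonal part of $S_t$.
\end{proof}

\begin{proposition}\label{P_cone}
Almost surely, $D_t=D_0$ for all $t\geq0$, and $D_0=-D_0$.
\end{proposition}

\begin{proof}
Let $\chi_t$ be the restriction of $\dist(\cdot,D_t)$ to $\Sph^{n-1}$. This function is continuous, takes values in $[0,1]$, and determines $D_t$. We regard it as a random element of the Hilbert space $L^2(\Sph^{n-1})$. By Lemma \ref{L_supports},
\begin{equation}\label{E_chi}
\chi_t(v)=\chi_0(\phi^{-t}v)\circ O_t(v)^{-1}.
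\end{equation}

\emph{Step 1. The cone does not depend on the scale.} Since $D_t\subset D_0$, we have $\chi_t\geq\chi_0\geq0$. By \eqref{E_chi} and the invariance of $\mu$,
\[
\int\|\chi_t\|^2\,d\mu=\int\|\chi_0\|^2\,d\mu .
\]
Hence $\chi_t=\chi_0$ and $D_t=D_0$ almost surely.

\emph{Step 2. The cone depends only on the future.} Since $O_t$ is $\FF_t$-measurable and acts isometrically on $L^2(\Sph^{n-1})$, Step 1 and \eqref{E_chi} give
\begin{align*}
\int\big\|\chi_0-\mathbb E[\chi_0\,|\,\FF_t]\big\|^2d\mu
&=\int\big\|\chi_t-\mathbb E[\chi_t\,|\,\FF_t]\big\|^2d\mu\\
&=\int\big\|\chi_0-\mathbb E[\chi_0\,|\,\FF_0]\big\|^2d\mu .
\end{align*}
The variable $\chi_0$ is a function of the whole process $(\gamma_s)_{s\in\Z}$. So the first integral tends to zero as $t\to\infty$, by martingale convergence. The last integral therefore vanishes, and $D_0$ is almost surely equal to an $\FF_0$-measurable cone.

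\emph{Step 3. The cone is symmetric.} Both $Y_0$ and $D_0=\cone(Y_0,Z)$ are functions of the future, and $\nu_0$ is the law of $Z$ given the future. Thus, for almost every $v$,
\[
\cone\big(Y_0(v),z\big)=D_0(v)\qquad\text{for $\nu_0(v)$-almost every }z .
\]
Since $Z(v)\in Y_0(v)$, each such $z$ satisfies $Z(v)-z\in D_0(v)$. These points $z$ are dense in $Y_0(v)$, and $D_0(v)$ is closed. Hence $Z(v)-z\in D_0(v)$ for all $z\in Y_0(v)$, which means $-D_0(v)\subset D_0(v)$.
\end{proof}

\subsection{The projection formula}\label{Ss_proj}

Set $A(v):=\aff Y_0(v)$. This affine subspace is a function of the future of $v$.

\begin{proposition}\label{P_proj}
Assume $\tau(\LL)\leq1$. There is a set $K_0\subset K$ of full measure such that, for every $v\in K_0$ and every leaf $(\eta(v),\xi')$ with $\xi'\neq\xi(v)$,
\begin{equation}\label{E_proj}
\iota_{\xi(v)}\big(\eta(v)\big)=\mathtt p_{A(v)}\big(\iota_{\xi(v)}(\xi')\big).
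\end{equation}
\end{proposition}

\begin{proof}
Let $K_0$ be the set on which Lemma \ref{L_supports} and Proposition \ref{P_cone} hold. Take $v\in K_0$ and $\xi'$ as in the statement, and put $X:=\iota_{\xi}(\xi')$.

Fix $\eps>0$. For large $t$, the set $Y_t\subset P_\xi$ lies in the neighborhood of $Z$ given by Proposition \ref{P_nearest}. By homogeneity and continuity,
\[
e\cdot(X-Z)\leq\eps|e|\qquad\forall\,e\in D_t=D_0 .
\]
Letting $\eps\to0$ and using $D_0=-D_0$, we find $e\cdot(X-Z)=0$ for all $e\in D_0$. So $X-Z$ is orthogonal to $A(v)$. Since $Z\in A(v)$, this is \eqref{E_proj}.
\end{proof}

\section{Proof of Theorem \ref{T_twist}}\label{S_proof}

\subsection{Vanishing of the entropy}

We keep the notation of Section \ref{S_disint}.

\begin{proposition}\label{P_info}
If $\tau(\LL)\leq1$, then $H(g_m)=o(m)$ as $m\to\infty$.
\end{proposition}

\begin{proof}
Let $e_m$ be the quantity \eqref{E_excess} for the process $(\gamma_t)$.

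\emph{Step 1. The case in which the past determines $\xi$.} By \eqref{E_cocycle} and Point (3) of Lemma \ref{L_geo}, the value of $\xi$ confines $g_mo$ to a ball of fixed radius. It therefore leaves at most $c$ possibilities for $g_m$. If $\xi$ is a function of the past, then $H(g_m\,|\,\PP_0)\leq\log c$. Since $g_m$ is a function of $\gamma_1,\dots,\gamma_m$,
\[
H(g_m)\leq H(g_m\,|\,\PP_0)+e_m=o(m).
\]
By Lemma \ref{L_dicho}, we may now assume that the conditional law of $\xi$ given the past has no atoms.

\emph{Step 2. A second future.} Let $(v,v')$ be a random pair in $K\times K$, obtained by choosing a past $(\gamma_t)_{t\leq0}$ according to $\mu$, and then choosing $v$ and $v'$ independently according to the conditional measure of $\mu$ given this past. Call $\mathbb P$ its law. Both marginals are equal to $\mu$. Primed variables refer to $v'$, and all the others to $v$.

Almost surely $v\in K_0$, $\eta'=\eta$ and, by the absence of atoms, $\xi'\neq\xi$. Thus the events
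\[
E_m:=\big\{v\in K_0,\ \eta'=\eta,\ |\xi'-\xi|\geq e^{-m}\big\}
\]
satisfy $\mathbb P(E_m)\to1$. Set
\[
V:=(\gamma_{1-m},\dots,\gamma_0),\qquad W:=(\gamma'_1,\dots,\gamma'_{3m}),\qquad \GG:=\FF_0\vee\sigma(W).
\]

\emph{Step 3. The two futures almost determine $g_{-m}$.} Take two pairs $(v_1,v_1')$, $(v_2,v_2')$ in $E_m$, such that $v_1,v_2$ have the same future and $v_1',v_2'$ give the same value of $W$. We use the subscripts $1$, $2$ for the corresponding variables. The point $\xi$ and the subspace $A$ are the same for the two pairs.

The element $g'_{3m}$ is also the same. By \eqref{E_cocycle} and Point (2) of Lemma \ref{L_geo}, $|\xi'_1-\xi'_2|\leq ce^{-3m}$. By \eqref{E_inv} and the definition of $E_m$,
\[
|\iota_\xi(\xi'_1)-\iota_\xi(\xi'_2)|\leq ce^{-3m}e^{2m}=ce^{-m}.
\]
Proposition \ref{P_proj} applies to both pairs, and $\mathtt p_A$ is $1$-Lipschitz. Using \eqref{E_inv} once more, we get
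\[
|\eta_1-\eta_2|\leq4\,|\iota_\xi(\eta_1)-\iota_\xi(\eta_2)|\leq ce^{-m}.
\]
By \eqref{E_cocycle} and Point (3) of Lemma \ref{L_geo}, the points $g_{-m}(v_1)o$ and $g_{-m}(v_2)o$ are at distance at most $c$.

Hence, on $E_m$, the data generating $\GG$ leave at most $c$ possibilities for $g_{-m}$. Outside $E_m$ there are at most $(\#\mathcal A)^m$. Conditioning also on whether $E_m$ occurs, we obtain
\begin{equation}\label{E_step3}
H(g_{-m}\,|\,\GG)\leq\log2+\log c+\big(1-\mathbb P(E_m)\big)\,m\log\#\mathcal A=o(m).
\end{equation}

\emph{Step 4. The two futures carry little information on the past.} By Section \ref{Ss_cond},
\[
H(V)-H(V\,|\,\FF_0)=e_m .
\]
Since $W$ is independent of $v$ given the past, we also have $H(W\,|\,v)=H(W\,|\,\PP_0)=H(W)-e_{3m}$. The symmetry of conditional mutual information then gives
\begin{align*}
H(V\,|\,\FF_0)-H(V\,|\,\GG)&=H(W\,|\,\FF_0)-H(W\,|\,\FF_0,V)\\
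&\leq H(W)-H(W\,|\,v)=e_{3m}.
\end{align*}
As $g_{-m}$ is a function of $V$, it follows that
\begin{equation}\label{E_step4}
H(g_{-m})-H(g_{-m}\,|\,\GG)\leq H(V)-H(V\,|\,\GG)\leq e_m+e_{3m}=o(m).
\end{equation}
Adding \eqref{E_step3} and \eqref{E_step4} gives $H(g_{-m})=o(m)$. Finally $g_{-m}=(g_m\circ\phi^{-m})^{-1}$, so that $H(g_m)=H(g_{-m})$.
\end{proof}

\begin{proof}[Proof of Point (1) of Theorem \ref{T_twist}]
Let $\mu$ be ergodic on $K$. Let $G_m\subset\Gamma$ be the set of the values which $g_m$ takes with probability at least $e^{-2H(g_m)-1}$. Then $\#G_m\leq e^{2H(g_m)+1}$, and $\mu(g_m\in G_m)\geq1/2$ by Markov's inequality.

Fix $\eps>0$ and cover $B(o,R)$ by $c_\eps$ sets of diameter less than $\eps$. For $\gamma\in G_m$, cover $B(\gamma o,R)$ by the translates of these sets. If $g_m(v)=\gamma$, then $\ell_v(0)\in B(o,R)$ and $\ell_v(m)\in B(\gamma o,R)$. By convexity of the distance, two geodesics which are $\eps$-close at times $0$ and $m$ are $\eps$-close on the whole of $[0,m]$. Therefore
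\[
N_\mu(m,\eps)\leq c_\eps^2\,e^{2H(g_m)+1}.
\]
By Proposition \ref{P_info} and \eqref{E_katok}, $h_\mu(\phi)=0$. Since $\mu$ is arbitrary, \eqref{E_var} gives $h(\LL)=0$.
\end{proof}

\subsection{From entropy to dimension}

Point (2) of Theorem \ref{T_twist} follows from Point (1) and the next proposition. Recall that the packing dimension is at least the Hausdorff dimension, is at most the upper box dimension, and is stable under countable unions. The bound $\dim_{\mathcal H}|\LL|\geq1$ holds because $\LL$ has at least one leaf.

\begin{proposition}\label{P_dim}
The union of the sets $|\LL|$, over all compact laminations of $M$ with $h(\LL)=0$, has packing dimension at most one.
\end{proposition}

\begin{proof}
Fix $\eps>0$.

\emph{Step 1. A countable family of small sets.} Let $R,T$ be positive integers, and let $S\subset\Gamma$ satisfy $\#S\leq e^{\eps T}$. Denote by $F(S,T,R)$ the set of the points $\ell(0)$, where $\ell$ is any geodesic for which there is a sequence $(\beta_k)_{k\in\Z}$ in $\Gamma$ with
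\[
\beta_0=1,\qquad \beta_k^{-1}\beta_{k+1}\in S,\qquad \ell(kT)\in B(\beta_ko,R).
\]
For $k\geq1$, the pair $(\beta_{-k},\beta_k)$ takes at most $e^{2\eps kT}$ values. By Point (4) of Lemma \ref{L_geo}, the points $\ell(0)$ corresponding to one value lie within $ce^{-kT}$ of a geodesic segment of length at most $c$. They can thus be covered by $ce^{kT}$ balls of radius $e^{-kT}$. So $F(S,T,R)$ has upper box dimension at most $1+2\eps$. There are only countably many triples $(S,T,R)$.

\emph{Step 2. Each lamination is covered by one of these sets.} Let $h(\LL)=0$, and choose $R\in\N$ such that the projection of $B(o,R)$ contains $|\LL|$. Let $S_T$ be the set of the $\gamma\in\Gamma$ for which some leaf satisfies $\ell(0)\in B(o,R)$ and $\ell(T)\in B(\gamma o,R)$.

Take $r\in(0,1)$ such that $4r$ is smaller than the injectivity radius at every point of $|\LL|$. Let $\gamma,\gamma'\in S_T$ be given by leaves $\ell,\ell'$ whose initial vectors project to the same $d_T$-ball of radius $r$. By the choice of $r$, there is a single $\beta\in\Gamma$ with $d(\ell(t),\beta\ell'(t))\leq2r$ for all $t\in[0,T]$. Hence
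\[
d(o,\beta o)\leq2R+2,\qquad d(\gamma o,\beta\gamma'o)\leq2R+2 .
\]
Given $\gamma$, these bounds leave at most $c$ possibilities for $\gamma'$. Thus $\#S_T\leq c\,N(T,r)$, and by \eqref{E_var} there is $T$ with $\#S_T\leq e^{\eps T}$. By the choice of $R$ and the $\Gamma$-invariance of $\LL$, the set $|\LL|$ is contained in the projection of $F(S_T,T,R)$.

The union in the statement therefore has packing dimension at most $1+2\eps$, for every $\eps>0$.
\end{proof}

\section{Laminations with twist larger than one}\label{S_example}

In this section we prove Theorem \ref{T_sharp}. It is enough to treat $n=3$, since an example extends to $\HH^n\supset\HH^3$. We identify $\partial\HH^3$ with $\mathbb C\cup\{\infty\}$. The leaves will branch in an almost real direction in the future, and in an almost imaginary direction in the past. The parameter $s>0$ is small, and the constants in $O(\cdot)$ are absolute.

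\begin{proof}[Proof of Theorem \ref{T_sharp}]
\emph{Step 1. The group.} For $k\in\{-1,1\}$, define the M\"obius map $h_k$ by
\begin{equation}\label{E_gen}
\big(h_k(z)-ks\big)\Big(\frac1z+iks\Big)=s^4 .
\end{equation}
For small $s$ the four round discs
\[
U_k:=\big\{|z-ks|\leq s^2\big\},\qquad V_k:=\big\{|1/z+iks|\leq s^2\big\}
\]
are disjoint, and $h_k$ maps the exterior of $V_k$ onto the interior of $U_k$. So $h_{-1}$ and $h_1$ freely generate a classical Schottky group $\Gamma$, which is convex cocompact. The ends of its Cayley tree correspond bijectively to its limit points. An infinite reduced word starting with $h_k$ gives a point of $U_k$, and one starting with $h_k^{-1}$ gives a point of $V_k$.

For $\omega\in\{-1,1\}^{\Z}$ and $t\in\Z$, let $\xi_t$ and $\eta_t$ be the limit points given by the words
\[
h_{\omega_{t+1}}h_{\omega_{t+2}}\cdots\qquad\text{and}\qquad h_{\omega_t}^{-1}h_{\omega_{t-1}}^{-1}\cdots,
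\]
and put $y_t:=1/\eta_t$. Then
\begin{equation}\label{E_pos}
|\xi_t-\omega_{t+1}s|\leq s^2,\qquad |y_t+i\omega_ts|\leq s^2 .
\end{equation}
We have $\xi_{t-1}=h_{\omega_t}(\xi_t)$ and $\eta_{t-1}=h_{\omega_t}(\eta_t)$. So, if $\omega'$ is a second sequence with $\omega'_t=\omega_t$, then \eqref{E_gen} gives
\begin{align}
\xi_{t-1}-\xi'_{t-1}&=\frac{s^4(\xi_t-\xi'_t)}{(1+i\omega_ts\xi_t)(1+i\omega_ts\xi'_t)},\label{E_dxi}\\
y_t-y'_t&=\frac{s^4(y_{t-1}-y'_{t-1})}{(1-\omega_tsy_{t-1})(1-\omega_tsy'_{t-1})}.\label{E_dy}
\end{align}

\emph{Step 2. The leaves.} The rotation in \eqref{E_dxi} is governed by the angles
\begin{equation}\label{E_alpha}
\alpha_t(\omega):=\arg(1+i\omega_ts\xi_t)=\omega_t\omega_{t+1}s^2+O(s^3).
\end{equation}
Each $\alpha_t$ is a continuous function of $(\omega_u)_{u\geq t}$. The set
\[
\Omega:=\Big\{\omega:\ \Big|\sum_{t\in I}\alpha_t(\omega)\Big|\leq10s^2\ \text{ for every finite interval }I\subset\Z\Big\}
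\]
is compact and shift invariant. Step 4 will show that it is nonempty.

Let $\LL$ consist of the geodesics $(\eta_0(\omega),\xi_0(\omega))$, $\omega\in\Omega$, and of their $\Gamma$-translates. Each of them corresponds to a line in the Cayley tree which crosses all its edges in the positive direction. If the geodesic meets a given compact set, then this line passes within bounded distance of the identity. By the compactness and shift invariance of $\Omega$, the family $\LL$ is therefore closed. Its projection lies in the convex core, so it is compact.

\emph{Step 3. Disjointness and twist.} Take two distinct geodesics of $\LL$. If their lines share a ray, the geodesics have a common endpoint. They are then disjoint and do not enter Definition \ref{D_twist}.

Suppose that the lines are disjoint. Some edge separates them, and we can translate it to the edge from $1$ to some $h_k$. One geodesic then has both endpoints in $U_k$, and the other has both endpoints in the union of the other three discs. The geodesics lie in two half-spaces whose distance is positive and depends only on $s$. Such pairs are disjoint and do not contribute to the twist.

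In the remaining case the lines share a segment of $m\geq0$ edges. After a translation they are given by $\omega,\omega'\in\Omega$ which agree for $1\leq t\leq m$, and differ at $t=0$ and at $t=m+1$. Their cross ratios are $a=|1-w|$ and $b=|w|$, where
\[
w:=\frac{(\xi_0-\xi_0')(\eta_0-\eta_0')}{(\xi_0-\eta_0)(\xi_0'-\eta_0')}=\frac{(\xi_0-\xi'_0)(y_0'-y_0)}{(1-\xi_0y_0)(1-\xi_0'y_0')}=O(s^2).
\]
By \eqref{E_pos},
\[
\xi_m-\xi'_m=\pm2s\big(1+O(s)\big),\qquad y_0'-y_0=\pm2is\big(1+O(s)\big).
\]
By \eqref{E_dxi} and the definition of $\Omega$, the arguments of $\xi_0-\xi_0'$ and of $\xi_m-\xi'_m$ differ by at most $20s^2$. Hence $w\neq0$ and
\[
\arg w=\pm\frac\pi2+O(s),
\]
uniformly in $m$. In particular $w$ is not real, so $a+b>1$ and the geodesics are disjoint. Moreover
\[
1-a\leq\operatorname{Re}w\leq O(s)\,b .
\]
Reversing both orientations does not change $a$ and $b$. Reversing only one exchanges them, which gives a pair with $b$ close to $1$. So $\LL$ is a lamination, and Point (2) of Lemma \ref{L_twist} gives $\tau(\LL)\leq1+O(s)$. We fix $s$ so small that $\tau(\LL)\leq1+\eps$.

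\emph{Step 4. A Cantor set of asymptotic leaves.} By \eqref{E_alpha}, we may also assume that $0.9s^2\leq|\alpha_t|\leq1.1s^2$, and that $\alpha_t$ has the sign of $\omega_t\omega_{t+1}$.

Suppose that $\omega_t$ is given for $t>t_0$. We choose $\omega_{t_0},\omega_{t_0-1},\dots$ in this order, keeping track of the sums
\[
\Sigma_t:=\alpha_t+\dots+\alpha_{t_0},\qquad \Sigma_{t_0+1}:=0 .
\]
If $t$ is a multiple of $3$, the choice of $\omega_t$ is free. Otherwise we choose $\omega_t$ so that $\alpha_t<0$ when $\Sigma_{t+1}\geq0$, and $\alpha_t>0$ when $\Sigma_{t+1}<0$. A free step increases $|\Sigma|$ by at most $1.1s^2$, while any other step gives
\[
|\Sigma_t|\leq\max\big\{|\Sigma_{t+1}|-0.9s^2,\ 1.1s^2\big\}.
\]
By induction, $|\Sigma|\leq1.1s^2$ before each free step, and $|\Sigma|\leq2.2s^2$ always. So the sum of the $\alpha_t$ over any finite interval contained in $(-\infty,t_0]$ has modulus at most $4.4s^2$.

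Letting $t_0\to+\infty$ and taking a limit point, we find a sequence $\omega^*$ which satisfies this bound on all finite intervals. Now keep $\omega_t=\omega^*_t$ for $t\geq1$, and run the procedure with $t_0=0$. Every sequence of free choices produces an element of $\Omega$, and all these elements have the same $\xi_0$.

If two of them differ in one of the first $k$ free choices, the largest index at which they differ is $-j$, with $0\leq j\leq3k$. By \eqref{E_pos}, $|y_{-j}-y'_{-j}|\geq s$. Then \eqref{E_dy} gives
\[
|y_0-y_0'|\geq s\,(s^4/2)^{3k}.
\]
Make the free choices uniformly at random. The resulting law of $y_0$ gives mass at most $2^{-k}$ to each set of diameter less than $s(s^4/2)^{3k}$. By the mass distribution principle, the set of the endpoints $\eta_0$ so obtained has positive Hausdorff dimension.

Send $\xi_0$ to infinity in the upper half-space model. The corresponding leaves then fill the product of a set of positive dimension with a vertical half-line. Hence $\dim_{\mathcal H}|\LL|>1$, and $h(\LL)>0$ by Proposition \ref{P_dim}.
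\end{proof}

\section{Proof of Theorems \ref{T_stretch} and \ref{T_final}}\label{S_final}

\begin{proof}[Proof of Theorem \ref{T_stretch}]
Proposition \ref{P_ptolemy} gives $\tau(\LL)\leq1$, and Theorem \ref{T_twist} gives the entropy and the dimension. An $\R$-tree remains $\mathrm{CAT}(-1)$ when its metric is multiplied by a positive constant. In that case we can therefore reduce to $C=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_final}]
Under the assumptions of Point (1), Theorem 1.3 of \cite{GK} states that $E(j,\rho)$ is a nonempty geodesic lamination, that its projection to $j(\Gamma_0)\backslash\HH^n$ is compact, and that every minimizer multiplies distances by $C(j,\rho)$ on each leaf. The group $\Gamma_0$ is finitely generated, as part of the definition of geometrical finiteness in \cite{GK}. By Selberg's lemma, $j(\Gamma_0)$ has a torsion-free subgroup $\Gamma$ of finite index. The leaves form a compact lamination of $\Gamma\backslash\HH^n$, and Theorem \ref{T_stretch} applies with $N=\HH^n$.

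For Point (2), let $\tilde u:\HH^n\to\R$ be a lift of $u$, and set $f:=2\tilde u/L$. This map is $2$-Lipschitz, and the geodesics in the statement lift to those which $f$ stretches maximally. They form a closed $\Gamma$-invariant family, and they are pairwise disjoint by Proposition \ref{P_ptolemy}. If the family is nonempty, it is a compact lamination because $M$ is closed. Theorem \ref{T_stretch} then applies with $N=\R$.
\end{proof}

\appendix

\section{Notation}\label{A_notation}

\begin{tabbing}
\hspace{3.2cm}\=\kill
$\LL$, $|\LL|$, $K$ \> lamination, its projection to $M$, its unit tangent vectors\\
$h(\LL)$, $\tau(\LL)$ \> entropy and twist, Section \ref{S_intro}\\
$\delta$, $\theta$ \> distance and angle between two geodesics\\
$a$, $b$ \> cross ratios of two geodesics \eqref{E_ab}\\
$\iota_\xi$ \> inversion sending $\xi$ to infinity\\
$P_\xi$ \> image under $\iota_\xi$ of the backward endpoints of the leaves ending at $\xi$\\
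$\phi$ \> time one map of the geodesic flow\\
$g_t$, $\gamma_t$ \> coding of a leaf and its increments, Section \ref{Ss_coding}\\
$\FF_t$, $\PP_t$ \> future after time $-t$, past up to time $t$\\
$e_m$ \> information shared by a block and its past or future \eqref{E_excess}\\
$Z$ \> the point $\iota_\xi(\eta)$\\
$\nu_t$, $Y_t$, $D_t$ \> law of $Z$ given $\FF_t$, its support, its cone of directions at $Z$\\
$A$, $\mathtt p_A$ \> affine hull of $Y_0$, orthogonal projection on it
\end{tabbing}

\end{document}
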